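\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\def\eop{\hfill$\Box$\medskip}
\def\P{{\bf P}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\co{{\cal O}}
\def\re{\mathop{\rm Re}}

\begin{document}
\title{Permeable walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $T={\mathbb G}_m$ acts on a smooth complex projective variety
and on an ample line bundle over it. Each regular value $t$ of the moment map
gives a geometric invariant theory quotient, which is also a symplectic
reduced space. While $t$ stays in one chamber the quotient is a fixed variety
$Y$, and its symplectic class $c(t)$ is an affine function of $t$. At a wall
$q$ the class $c(q)$ vanishes on some rational curves in $Y$, and beyond the
wall $Y$ is replaced by another variety. The symplectic cuts of Lerman
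\cite{Lerman} and the algebraic cuts of Edidin and Graham \cite{E-G} give the
same formula for the resulting change in intersection numbers. In algebraic
geometry the change is forced, since $c(q)$ is not ample. One can ask whether
it is also forced in symplectic geometry. If $Y$ remains symplectic in the
class $c(t)$ as $t$ passes through $q$, we call the wall permeable.

Curves of area zero are known to be harmless when they can be removed by
deforming the complex structure near them. This happens for the elliptic
ruled surfaces in Calabi--Yau threefolds studied by Wilson \cite{Wilson}. In
real dimension four, Li and Usher \cite{L-U} construct symplectic forms which
are negative on curves of negative square. In higher dimensions, however, the
locus contracted at a wall is usually a projective space which survives every
small deformation. The first example is the exceptional plane over the
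singularity $\C^3/\mu_b$, where $\mu_b$ acts by scalars. This singularity is
rigid \cite{Sch}. The symplectic results on such singularities have also been
rigidity results: Zhou \cite{Z1,Z2} proved that the links of $\C^n/\mu_2$ for
$n\geq 3$, and of the terminal quotient singularities of dimension three,
have no exact symplectic filling.

We will show that many of these rigid walls are permeable. For threefold
quotients, a wall is permeable unless a Gromov--Witten invariant of the
contracted lines is nonzero. The same criterion holds in every dimension for
an isolated fixed point, if the contracted projective space has dimension at
most two or if no weight is below $-2$ (Theorem \ref{t.walls}). For other
weights we obtain a necessary condition and a sufficient condition, but we do
not close the gap between them. There are two applications. For every
$b\geq 4$ the link of $\C^3/\mu_b$ has an exact symplectic filling (Theorem
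\ref{t.fill}), so the rigidity of quotient singularities fails in symplectic
geometry. And there is a smooth complete toric variety which is symplectic,
although neither it nor any small deformation of it is K\"ahler (Theorem
\ref{t.toric}). To our knowledge these are the first examples of either kind.

The construction has two steps. We first add the real part of a locally
defined holomorphic 2-form, which leaves a form degenerate only along a
distribution on the contracted locus. The idea of removing curves with a
holomorphic 2-form comes from Lee and Parker \cite{L-P}. We then remove the
remaining degeneracy with Sullivan's duality between forms and cycles
\cite{Su}. For $\C^3/\mu_b$ the distribution is Jouanolou's foliation of the
plane, and what matters is that it has no invariant measure.

Throughout, varieties are defined over $\C$, and $J$ denotes the complex
structure on the real tangent bundle $TM$ of a complex manifold $M$. Norms
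are taken with respect to a fixed Hermitian metric. A 2-form $\gamma$ is
{\em positive} on a subset of $TM$ if $\gamma(u,Ju)>0$ for every nonzero $u$
in the subset; it need not have type $(1,1)$. The kernel of $\gamma$ is the
set of $u$ with $\gamma(u,\cdot)=0$. Two symplectic forms are deformation
equivalent if they are joined by a path of symplectic forms.

\section{Transient cones}

\subsection{Perturbing a degenerate form}

Let $M$ be a compact complex manifold, possibly with boundary. A real 2-form
$\sigma$ is {\em semi-taming} if $\sigma(u,Ju)\geq 0$ for all $u$.

\begin{lemma} \label{l.perturb}
Let $\sigma$ and $\gamma$ be closed real 2-forms, with $\sigma$ semi-taming
and $\gamma$ positive on $\ker\sigma$. Let $\kappa$ be a 2-form which is
positive on $TM$. If $\delta>0$ is sufficiently small, then
$\sigma+\delta\gamma+\tau\kappa$ is nondegenerate for all $\tau\geq 0$. In
particular $\sigma+\delta\gamma$ is symplectic, and its Chern classes are
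those of $M$. If $\kappa$ is K\"ahler, then $\sigma+\delta\gamma$ is
deformation equivalent to $\kappa$.
\end{lemma}

Proof: If not, there are positive numbers $\delta_k\to 0$, numbers
$\tau_k\geq 0$, and unit vectors $u_k$ in the kernel of
$\sigma+\delta_k\gamma+\tau_k\kappa$. We may assume that $u_k\to u$.
Evaluating on $Ju_k$ gives
$$
\delta_k\gamma(u_k,Ju_k)+\tau_k\kappa(u_k,Ju_k)\leq 0 .
$$
Hence $\tau_k\to 0$, and therefore $u\in\ker\sigma$. The same inequality
gives $\gamma(u,Ju)\leq 0$, which is a contradiction. \eop

\begin{defn}
A closed subset $K\subset TM$ which is invariant under $\C^*$ is transient if
some exact real 2-form is positive on $K$.
\end{defn}

For the rest of this section $M$ has no boundary. Let $K_1$ be the set of
unit vectors in $K$. A nonzero finite positive measure $\mu$ on $K_1$ defines
a nonzero positive current of bidimension $(1,1)$,
$$
S(\gamma)=\int_{K_1}\gamma(u,Ju)\,d\mu .
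$$
If $S$ is closed we call it a {\em cycle} of $K$. The next lemma is
Sullivan's \cite{Su}.

\begin{lemma} \label{l.sullivan}
$K$ is transient if and only if it has no cycle.
\end{lemma}

Proof: A cycle vanishes on exact forms, so a transient cone has no cycle.
Conversely, the functions $u\mapsto d\beta(u,Ju)$ form a linear subspace of
$C^0(K_1)$. Suppose that it misses the open cone of positive functions. By
the Hahn--Banach theorem there is a nonzero functional which vanishes on the
subspace and is nonnegative on the cone. This is a positive measure defining
a cycle. \eop

\subsection{Twisted one-forms on projective space}

Let $\eta$ be a holomorphic 1-form on $M$ with values in a vector bundle, and
put
$$
K(\eta)=\{u\in TM \mid \eta(u)=0\}.
$$
At a zero of $\eta$ this contains the whole tangent space. A cycle $S$ of
$K(\eta)$ satisfies $S\wedge\eta=0$. An irreducible algebraic curve is
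{\em integral} for $\eta$ if $\eta$ pulls back to zero on its smooth locus.

We will use three standard facts about a closed positive current of
bidimension $(1,1)$ (see \cite[Chapter III]{Dem}). If its support is finite,
it is zero. If it is supported on a curve, it is a nonnegative combination of
the components. Finally, the set where its Lelong number is at least $c>0$ is
analytic of dimension at most one (Siu's theorem).

If $v$ is a vector field on $\C^3$ whose coefficients are homogeneous of
degree $d$, let $\eta_v\in H^0(\P^2,\Omega^1(d+2))$ be the contraction of
$dx_0\wedge dx_1\wedge dx_2$ with $v$ and with the Euler field. Jouanolou
\cite[Chapter 4]{J} proved that if $d\geq 2$ and
\begin{equation} \label{e.jou}
v=x_1^d\,\partial_0+x_2^d\,\partial_1+x_0^d\,\partial_2,
\end{equation}
then $\eta_v$ has no integral curve. It is known that such a foliation
carries no closed positive current (see Brunella \cite{Br}). We recall the
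argument.

\begin{lemma} \label{l.jou}
If $d\geq 2$ and $v$ is given by $(\ref{e.jou})$, then $K(\eta_v)$ is
transient.
\end{lemma}

Proof: Write $\eta=\eta_v$. A zero of $\eta$ is a point where $v(x)=cx$. At
such a point all the $x_i$ are nonzero, so $c\neq 0$, and by rescaling $x$ we
may take $c=1$. Then $Dv(x)$ is conjugate, by a diagonal matrix, to $d$ times
a cyclic permutation. So near the zero the foliation is generated by a vector
field with eigenvalues $d\zeta-1$ and $d\bar\zeta-1$, where
$\zeta=e^{2\pi i/3}$. Their ratio $\lambda$ is not real. Thus the zeros are
isolated, and by Poincar\'e's linearization theorem the foliation is
generated near each of them by $z\partial_z+\lambda w\partial_w$ in suitable
coordinates.

Suppose that $S$ is a cycle. Away from the zeros choose local coordinates in
which $\eta$ is a multiple of $dw$. Since $S\wedge\eta=0$ and $dS=0$, we have
$S=\int[w=c]\,d\nu(c)$ for a locally finite positive measure $\nu$, and these
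transverse measures are invariant under holonomy. An atom of $\nu$ would give
an integral curve, by the theorems of Siu and Chow. So there are no atoms.

Now work in the linearizing coordinates at a zero. The holonomy of the leaf
$w=0$ is $w\mapsto e^{2\pi i\lambda}w$, and $|e^{2\pi i\lambda}|\neq 1$. A
small transverse disc centered on this leaf therefore has the same measure as
arbitrarily small concentric discs, so it has measure zero. Every leaf near
the origin, except $z=0$, meets this disc. Since $z=0$ is not an atom, $S$
vanishes near the origin. Thus the support of $S$ contains no zero of $\eta$.

Let $D$ be the Chern connection of the standard metric on $\co(d+2)$, and let
$\Theta$ be its curvature, so that $i\Theta$ is a K\"ahler form. Away from
the zeros we can write $D\eta=\phi\wedge\eta$ for a smooth 1-form $\phi$,
because $D\eta$ has type $(2,0)$. Then
$$
\Theta\wedge\eta=D^2\eta=d\phi\wedge\eta ,
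$$
so $\Theta$ and $d\phi$ agree on the leaves. Let $\chi$ be a function equal
to $1$ near the support of $S$ and to $0$ near the zeros. We obtain
$0<S(i\Theta)=iS(d(\chi\phi))=0$. Hence there is no cycle. \eop

\begin{lemma} \label{l.forms}
Let $r\geq 2$, and let $b_1,\ldots,b_s$ be positive integers. Assume either

$(i)$ at least $2r-3$ of the $b_j$ are greater than $1$, or

$(ii)$ $r\leq 3$ and $\sum(b_j-1)\geq 2r-3$.

\noindent Then there are $\eta_j\in H^0(\P^{r-1},\Omega^1(b_j))$ such that
$K(\eta_1,\ldots,\eta_s)$ is transient.
\end{lemma}

Proof: Any $\eta_j$ not specified below is taken to be zero.

(i) For $b\geq 2$ the bundle $\Omega^1(b)$ is globally generated. Its
sections therefore give a base point free linear system on the variety of
tangent directions to $\P^{r-1}$, which has dimension $2r-3$. So $2r-3$
general forms annihilate only finitely many directions. A cycle would have
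finite support, so there is none.

(ii) If $r=2$ then (i) applies, so let $r=3$. If some $b_j\geq 4$, use Lemma
\ref{l.jou}. If three of the $b_j$ exceed $1$, use (i). In the remaining case
we may assume that $b_1\in\{2,3\}$ and $b_2=3$. Choose independent linear
forms $l,l'$ vanishing at $p=[1:1:1]$, and put
$$
\eta_1=l^{\,b_1-2}(l\,dl'-l'\,dl),\qquad
\eta_2=\eta_v,\quad v=x_1\partial_1+2x_2\partial_2 .
$$
The integral curves of $\eta_1$ are the lines through $p$, while the only
integral lines of $\eta_2$ are the coordinate lines. Hence the two forms have
no common integral curve, and $\eta_1\wedge\eta_2\neq 0$. A cycle would be
supported on the curve $\eta_1\wedge\eta_2=0$, so it would be a combination
of common integral curves. \eop

\section{Symplectic forms on quotients}

\subsection{Review of walls}

Let $T$ act on $\C^r\times\C^s$ with weights $1,\ldots,1,-b_1,\ldots,-b_s$,
where $r\geq 2$, $s\geq 1$ and $b_j\geq 1$. The quotient of
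$(\C^r-0)\times\C^s$ is the total space of $\bigoplus\co(-b_j)$ over
$\P^{r-1}$. Its map to the affine quotient contracts the zero section and is
an isomorphism elsewhere. We call this map the standard contraction of type
$(r;b_1,\ldots,b_s)$.

\begin{defn}
A wall is a holomorphic map $\pi:Y\rightarrow W\subset\P^N$ from a compact
complex manifold onto a projective variety, with a closed smooth subvariety
$F\subset W$, such that $\pi$ is an isomorphism over $W-F$, and over a
neighborhood of each point of $F$ it is analytically isomorphic to the
product of a standard contraction and the identity of an open subset of $F$.
\end{defn}

This is the form taken by the walls of the introduction. Suppose that the
fixed locus at the level $q$ is $F$, that its normal weights are as above,
and that $T$ acts freely on the stable set of the adjacent chamber which
corresponds to $(\C^r-0)\times\C^s$. By Luna's slice theorem, the map from
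the quotient $Y$ in that chamber to the quotient $W$ at $q$ is a wall (cf.
\cite{Th}). The class $c(q)$ is a positive multiple of the class of
$$
\omega_0=\pi^*\omega_{FS},
$$
where $\omega_{FS}$ is the Fubini--Study form.

\begin{defn}
A wall with $Y$ projective is permeable if the class $[\omega_0]$ contains a
symplectic form which is deformation equivalent to a K\"ahler form on $Y$.
\end{defn}

Nondegeneracy is an open condition, so all classes near $[\omega_0]$ then
contain such forms. In particular this is true of $c(t)$ for $t$ near $q$, on
either side.

Let $E=\pi^{-1}(F)$, let $E_f\cong\P^{r-1}$ be its fiber over $f\in F$, and
let $\nu$ be the normal bundle of $E$ in $Y$. Let ${\cal H}$ be the vector
bundle on $F$ with fibers
$$
{\cal H}_f=H^0(E_f,\Omega^1_{E_f}\otimes\nu^*)\cong
\bigoplus_j H^0(\P^{r-1},\Omega^1(b_j)).
$$
For a smooth section $\eta$ of ${\cal H}$, let $K(\eta)\subset TY$ be the
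union of the cones $K(\eta_f)\subset TE_f$.

\subsection{Crossing a wall}

We prove two theorems about walls. The first reduces the construction of a
symplectic form on $Y$ to the question studied in Section 2.

\begin{thm} \label{t.cross}
Let $\pi:Y\rightarrow W$ be a wall and $\eta$ a smooth section of ${\cal H}$.

$(a)$ The class $[\omega_0]$ contains a semi-taming form $\sigma$ with
$\ker\sigma=K(\eta)$.

$(b)$ If $Y$ is projective and $K(\eta_f)$ is transient in $E_f$ for every
$f\in F$, then the wall is permeable.
\end{thm}

Proof: (a) Work first over one of the product neighborhoods in the definition
of a wall. Let $z_i$ be standard affine coordinates on $\P^{r-1}$, and let
$y_j$ be the corresponding fiber coordinate on $\co(-b_j)$. The functions
$y_j$ and $z_iy_j$ are pulled back from $W$. It follows that $\ker d\pi$
consists of the vectors tangent to the fibers $E_f$.

An element $h=(h_j)$ of $\bigoplus H^0(\P^{r-1},\Omega^1(b_j))$ defines a
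holomorphic 1-form
$$
\theta_h=\sum y_jh_j
$$
over this neighborhood. It vanishes at the points of $E$. Since
$y_j\,dz_i=d(z_iy_j)-z_i\,dy_j$, on each compact set there is an estimate
\begin{equation} \label{e.est}
|\theta_h(u)|\leq C\,|d\pi(u)| .
\end{equation}
At a point of $E$ we have $d\theta_h=\sum dy_j\wedge h_j$. So if $u$ is
tangent to $E_f$, and $v$ is any tangent vector to $Y$ at the same point,
with image $\bar v$ in $\nu$, then
\begin{equation} \label{e.dtheta}
d\theta_h(v,u)=\langle h(u),\bar v\rangle .
\end{equation}

By a partition of unity, $\eta$ is a finite sum $\sum g_ah^{(a)}$, where each
$h^{(a)}$ is constant in some product neighborhood and $g_a$ is a smooth
complex function on $F$ with compact support in that neighborhood. Extend
$g_a$ to a smooth function on $\P^N$ whose support meets $W$ inside the
neighborhood. Put
$$
\theta=\sum(g_a\circ\pi)\,\theta_{h^{(a)}},\qquad
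\sigma=\omega_0+\epsilon\re d\theta .
$$
The forms $d\theta_{h^{(a)}}$ have type $(2,0)$, so they vanish on every pair
$(u,Ju)$. The other terms of $d\theta$ are the forms
$\pi^*dg_a\wedge\theta_{h^{(a)}}$. By (\ref{e.est}) we conclude that
$|d\theta(u,Ju)|\leq C'|d\pi(u)|^2$ on all of $TY$. Hence, for small
$\epsilon>0$,
$$
\sigma(u,Ju)\geq {\textstyle\frac12}\,\omega_0(u,Ju).
$$
Thus $\sigma$ is semi-taming and $\ker\sigma\subset\ker d\pi$. If $u$ is
tangent to $E_f$, then (\ref{e.dtheta}) gives
$\sigma(v,u)=\epsilon\re\langle\eta_f(u),\bar v\rangle$. This vanishes for
all $v$ exactly when $\eta_f(u)=0$, which proves (a).

(b) For each $f\in F$ choose a real 1-form on $E_f$ whose differential is
positive on $K(\eta_f)$, and extend it to a 1-form $\beta_f$ on $Y$. The unit
vectors of $K(\eta)$ form a compact set, so $d\beta_f$ is positive on
$K(\eta_{f'})$ for all $f'$ in a neighborhood of $f$. Choose a finite
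partition of unity $\psi_k$ on $F$ subordinate to such neighborhoods of
points $f_k$, and extend each $\psi_k$ smoothly to $\P^N$. Put
$$
\gamma=d\sum(\psi_k\circ\pi)\,\beta_{f_k}.
$$
If $u\in K(\eta_f)$ is nonzero, then $d\pi(u)=d\pi(Ju)=0$, so
$$
\gamma(u,Ju)=\sum\psi_k(f)\,d\beta_{f_k}(u,Ju)>0 .
$$
Thus $\gamma$ is exact and positive on $\ker\sigma$, and Lemma
\ref{l.perturb} proves (b). \eop

The second theorem compares this construction with the obstruction coming
from the contracted lines.

\begin{thm} \label{t.walls}
Let $\pi:Y\rightarrow W$ be a wall of type $(r;b_1,\ldots,b_s)$, with $Y$
projective and $F$ connected. Put $\rho=\sum(b_j-1)$.

$(a)$ If $F$ is a point and $\rho\leq 2r-4$, the wall is not permeable.

$(b)$ If $F$ is a point and at least $2r-3$ of the $b_j$ exceed $1$, the wall
is permeable.

$(c)$ Suppose that $F$ is a point, and that either $r\leq 3$ or all
$b_j\leq 2$. Then the wall is permeable if and only if $\rho\geq 2r-3$.

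$(d)$ If $\dim Y=3$, the permeable walls are exactly the following:

\quad $F$ is a point, and the type is $(2;b_1,b_2)$ with $(b_1,b_2)\neq(1,1)$;

\quad $F$ is a point, and the type is $(3;b)$ with $b\geq 4$;

\quad $F$ is a curve, and the type is $(2;b)$ with $b\geq 3$, or with $b=2$
and $\deg{\cal H}=0$.
\end{thm}

Proof: Let $\ell$ be the class of a line in a fiber $E_f$. Gromov--Witten
invariants depend only on the deformation class of the symplectic form, and
they may be computed algebraically \cite{L-T}. So if some invariant in the
class $\ell$ is nonzero, every symplectic form deformation equivalent to a
K\"ahler form has positive integral over $\ell$. The wall is then not
permeable.

A genus zero stable map of class $\ell$ is contracted by $\pi$, so it is an
isomorphism onto a line $C$ in some $E_f$. The space $G$ of these lines is a
$Gr(2,r)$-bundle over $F$. Since $H^0(C,\nu)=0$, the moduli space of stable
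maps is smooth and equal to $G$. Its obstruction bundle has fibers
$H^1(C,\nu)$. By Serre duality this is the dual of the bundle ${\cal E}$ of
rank $\rho$ with fibers $H^0(C,\Omega^1_C\otimes\nu^*)$. The virtual class is
therefore $(-1)^\rho c_\rho({\cal E})\cap[G]$ (see \cite{B-F}).

(a) Here $G=Gr(2,r)$ has dimension $2r-4$. If ${\cal S}$ is the tautological
subbundle, then ${\cal E}={\cal G}\otimes\det{\cal S}^*$, where
$$
{\cal G}=\bigoplus_{b_j\geq 2}{\rm Sym}^{b_j-2}{\cal S}^*
$$
is globally generated. Let $\xi=c_1({\cal S}^*)$. Inserting the square of an
ample class of $Y$ contributes a positive multiple of $\xi$. Up to a nonzero
factor, the invariant with $2r-4-\rho$ such insertions is
$$
\int_G c_\rho({\cal E})\,\xi^{2r-4-\rho}
=\sum_{i=0}^{\rho}\int_G c_i({\cal G})\,\xi^{2r-4-i}.
$$
Every term is nonnegative, and the term with $i=0$ is positive. This proves
(a).

Part (b) follows from Theorem \ref{t.cross}(b) and Lemma \ref{l.forms}(i). If
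all $b_j\leq 2$, then $\rho$ is the number of $b_j$ exceeding $1$, so (c)
follows from (a) and (b). If $r\leq 3$, use Lemma \ref{l.forms}(ii) instead.

(d) We have $\dim F+r+s=4$. If $F$ is a point, apply (c). Otherwise $F$ is a
curve and the type is $(2;b)$. Then $G=F$, and ${\cal E}={\cal H}$ has rank
$b-1$. If $b=1$, the invariant with one insertion of the square of an ample
class is the degree of the surface $E$, which is nonzero. If $b=2$, the
invariant with no insertions is $-\deg{\cal H}$. In the remaining cases,
those listed in (d), ${\cal H}$ has a nowhere vanishing smooth section
$\eta$. Each $\eta_f$ then has finitely many zeros on $E_f\cong\P^1$, so
$K(\eta_f)$ has no cycle. By Lemma \ref{l.sullivan} and Theorem
\ref{t.cross}(b) the wall is permeable. \eop

{\bf Remark.} If $F$ is a point and $r\geq 3$, then $H^1(E,\nu)=0$, so $E$
persists under small deformations of $Y$ \cite{Kod}. The forms of Theorem
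\ref{t.walls} therefore do not come from nearby complex structures. For the
type $(3;b)$ more is true. The class $[E]$ is nonzero and
$[E]\cup[\omega_0]=0$, so by the hard Lefschetz theorem $[\omega_0]$ is not a
K\"ahler class for any complex structure. (A K\"ahler form which deforms to a
symplectic form violating hard Lefschetz was found earlier, by a different
method, by Cho \cite{Cho}.)

\subsection{Fillings of links}

An exact filling of a contact manifold is a compact manifold $M$, with that
boundary, together with a 1-form $\lambda$ such that $d\lambda$ is
symplectic, the vector field dual to $\lambda$ points outward along the
boundary, and $\lambda$ restricts to a contact form for the given structure.
If $L$ is an ample line bundle with a metric of positive curvature, the
connection form on the unit circle bundle of $L^{-1}$ defines the standard
contact structure on that bundle. For $L=\co_{\P^2}(b)$ this contact manifold
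is the link $S^5/\mu_b$ of $\C^3/\mu_b$.

\begin{thm} \label{t.fill}
Let $A$ be an ample, globally generated line bundle on a smooth projective
surface $Z$, and let $b\geq 4$. Then the unit disc bundle of $A^{-b}$ is an
exact filling of the standard contact structure on its boundary. In
particular $S^5/\mu_b$ has an exact filling for every $b\geq 4$.
\end{thm}

Proof: Three general sections of $A$ define a morphism $g:Z\rightarrow\P^2$.
Let $\eta_v$ be the form of Lemma \ref{l.jou} with $d=b-2$, and put
$\eta=g^*\eta_v\in H^0(Z,\Omega^1_Z\otimes A^b)$. Suppose that $S$ is a cycle
of $K(\eta)$. The current $g_*S$ is closed, and it is given by a positive
measure on the unit vectors of $K(\eta_v)$. It is nonzero, because $S$ is
closed and $g^*\omega_{FS}$ is cohomologous to a K\"ahler form. This
contradicts Lemma \ref{l.jou}. So by Lemma \ref{l.sullivan} there is a real
1-form $\beta$ on $Z$ with $d\beta$ positive on $K(\eta)$.

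Let $p:M\rightarrow Z$ be the unit disc bundle, and let $y$ be the
tautological section of $p^*A^{-b}$. Put $\lambda_0=d^c|y|^2$. The form
$d\lambda_0$ is a semipositive $(1,1)$-form. It is K\"ahler off the zero
section, and its kernel on the zero section is $TZ$. On the boundary
$\lambda_0$ is a positive multiple of the connection form, and its dual
vector field is radial and points outward.

The 1-form $\theta=\langle y,p^*\eta\rangle$ is holomorphic. Let $\chi$ be a
function equal to $1$ near the zero section and to $0$ near the boundary, and
put
$$
\sigma=d(\lambda_0+\epsilon\chi\re\theta).
$$
Outside the support of $d\chi$ we have $\sigma(u,Ju)=d\lambda_0(u,Ju)$. On
that support $d\lambda_0$ is positive, and hence so is $\sigma$ for small
$\epsilon>0$. Thus $\sigma$ is semi-taming. The computation
(\ref{e.dtheta}) shows that its kernel is $K(\eta)\subset TZ$. The form
$d(\chi p^*\beta)$ is positive on this kernel. By Lemma \ref{l.perturb},
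$$
\lambda=\lambda_0+\chi\,(\epsilon\re\theta+\delta p^*\beta)
$$
has symplectic differential for small $\delta>0$. It equals $\lambda_0$ near
the boundary. \eop

{\bf Remark.} For $b\geq 2$ the link $S^5/\mu_b$ has no Stein filling, by a
well known argument. Such a filling would have fundamental group $\mu_b$. Its
universal cover would be an exact filling of $S^5$, hence a ball by the
theorem of Eliashberg, Floer and McDuff \cite{McD}, and $\mu_b$ cannot act
freely on a ball. The first exact fillings which are not Stein are also in
\cite{McD}. Mitsumatsu \cite{Mi} obtained such fillings from Anosov flows,
and the foliation of Lemma \ref{l.jou} plays a similar role here.

\subsection{Nonprojective quotients}

A smooth complete toric variety is a geometric quotient of an open subset of
affine space by a torus. It is a symplectic reduction of that affine space
exactly when it is projective. Since Theorem \ref{t.cross}(a) does not assume
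projectivity, we can use it to put symplectic forms on other quotients.

\begin{thm} \label{t.toric}
In dimensions $4$ and $7$ there is a smooth complete toric variety $Y$ which
is not K\"ahler, but has a symplectic form with the Chern classes of $Y$. In
dimension $7$ it can be chosen so that no small deformation of $Y$ is
K\"ahler.
\end{thm}

Proof: Let $r=2$ or $3$, and put $m=2r-3$ and $n=3r-2$. Let $\Lambda$ be the
abelian group with generators
$a_1,\ldots,a_r,c_1,c_2,d_1,\ldots,d_m,x,y$ and relations
$$
\begin{array}{lrcl}
R_1: & a_1+a_2+a' &=& c_1+c_2+2d,\\
R_2: & c_1+x+d &=& a_1+y+2a',\\
R_3: & c_2+y+d+a' &=& a_2+x .
\end{array}
$$
Here $d=\sum d_j$, and $a'$ is $a_3$ if $r=3$ and zero if $r=2$. The three
relations sum to zero, and $\Lambda$ is free of rank $n+1$. Let $C$ be the
cone spanned by the generators. It is strictly convex, since in any
combination of the relations the coefficients of $a_i$ and $c_i$ are opposite
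for $i=1,2$, and they all vanish only for the zero combination.

The relations $R_1$, $R_2$, $R_3$ omit the pairs $\{x,y\}$, $\{a_2,c_2\}$,
$\{a_1,c_1\}$ respectively. Let $m_i$ be the linear form on $\Lambda$ which
is $1$ on the pair omitted by $R_i$ and $0$ on the other generators. Its
kernel is generated by the $n+1$ vectors occurring in $R_i$, subject to the
single relation $R_i$. These vectors span a facet $C_i$ of $C$.

Put $e=x+a_1+a_2$. Then $m_i(e)=1$ for all $i$. A linear form which is
nonnegative on $C$ and vanishes at $e$ vanishes on all the generators, by
$R_3$ and then $R_2$. So $e$ is interior to $C$. The proper faces of $C$
therefore project to a complete fan in $\Lambda/\Z e$. This fan is
projective, because the boundary of $C$ is the graph of a strictly convex
support function. The projection identifies $\ker m_i$ with $\Lambda/\Z e$.

Deleting any one vector on the left side of $R_i$ from the generators of
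$C_i$ leaves a basis of the lattice. Every proper face of $C_i$ omits such a
vector, so it is smooth. We can therefore resolve all the other singular
cones by star subdivisions without changing the $C_i$. This gives a
projective toric variety $W$ with exactly three singular points. Now
subdivide each $C_i$ into the cones spanned by these bases. The result is a
smooth complete toric variety $Y$ of dimension $n$, and $Y\rightarrow W$ is a
wall for which $F$ consists of three points. The type at the $i$-th point is
given by the number of vectors on the left side of $R_i$ and the coefficients
on the right side. Let $E_i$ be the fiber over this point and $\ell_i$ the
class of a line in $E_i$.

The intersection numbers of $\ell_i$ with the toric divisors are the
coefficients of $R_i$, written as the left side minus the right side. Hence
\begin{equation} \label{e.null}
\ell_1+\ell_2+\ell_3=0
\end{equation}
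in $H_2(Y,\Z)$, and $Y$ is not K\"ahler. If $r=3$, each $E_i$ is a projective
space of dimension at least two whose normal bundle is a sum of line bundles,
and so has no $H^1$. By Kodaira's stability theorem \cite{Kod} the three
projective spaces persist in every small deformation of $Y$. So does
(\ref{e.null}), and no small deformation is K\"ahler.

It remains to construct the symplectic form. The normal bundle of
$E_1\cong\P^{r-1}$ is $\co(-1)^2\oplus\co(-2)^m$. Since $m=\binom r2$, we may
take a basis of $H^0(\P^{r-1},\Omega^1(2))$ as the last $m$ components of
$\eta$ on $E_1$. These forms generate $\Omega^1(2)$, so they annihilate no
nonzero vector. Take $\eta=0$ on $E_2$ and $E_3$. Theorem \ref{t.cross}(a)
gives a closed semi-taming form $\sigma$ whose nonzero null vectors are those
tangent to $E_2$ or $E_3$.

Let $\alpha$ be the class of the toric divisor corresponding to $d_1$. Then
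$\alpha\cdot\ell_2=\alpha\cdot\ell_3=1$. So $\alpha$ is represented by a
closed form $\gamma$ which restricts to a K\"ahler form on each of the
disjoint submanifolds $E_2$ and $E_3$. By Lemma \ref{l.perturb},
$\sigma+\delta\gamma$ is symplectic for small $\delta>0$, and it has the
Chern classes of $Y$. \eop

\end{document}
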